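# The exact sample complexity of low-memory tensor PCA

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, including the leading constant, how many samples a one-pass algorithm with near-linear memory needs for order-$k$ tensor PCA, for every $k\ge3$. We also determine its optimal error above that threshold. Stochastic gradient ascent on a single vector attains both, under only a fourth-moment assumption on the noise. The threshold is $N\lambda^2\sim\frac\pi6d^{3/2}$ for $k=3$ and $N\lambda^2\sim\frac1{24}d^2\log d$ for $k=4$. With many passes the exact thresholds become $\frac16d^{3/2}$ and $\frac1{12}d^2$. The lower bounds are unconditional.

## 1. Results

Fix $k\ge3$. We observe independent tensors
$$T_n=\lambda v^{\otimes k}+E_n,\qquad n=1,\dots,N,$$
where $v\in\mathbb R^d$ is an unknown unit vector. The loss of a unit vector $\hat v$ is $\mathcal L=1-\langle\hat v,v\rangle^2$. It satisfies $\mathcal L\le\min_\pm|\hat v\pm v|^2\le2\mathcal L$.

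Limits are taken as $d\to\infty$, and "w.h.p." means with probability $1-o(1)$. Tensor norms are Frobenius norms. Constants $C$ may depend on every parameter declared fixed.

### 1.1 Previous results

Ding, Gu, Liu and Fang [DGLF] analyse a one-pass gradient method with $d^2$ parameters. For even $k$ and isotropic sub-Gaussian noise, their main theorem needs $N\lambda^2\gtrsim d^{k/2}\log^{11/2}d$. It gives loss $\tilde O\big(d^{k/8+3/2}/(N\lambda^2\sqrt\delta)\big)$ with probability $1-\delta$. For odd $k\ge5$ they need $N\lambda^2\ge d^{(k+1)/2}\operatorname{polylog}d$, or $d^{k/2}\operatorname{polylog}d$ after a partial-trace initialization. An asymmetric extension appears in [DLF].

Several other methods reach the scale $d^{k/2}$.

- Partial traces [HSSS] and landscape smoothing [ADGM, BCR] do so offline.
- For single-index models, smoothed online SGD needs $\tilde O(d^{k/2})$ samples and then has error $O(d/N)$ [DNGL].
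- Averaged Langevin and Glauber dynamics, which reuse the data, succeed when $N\lambda^2\gtrsim d^{k/2}$ [WDL, DS].

With polynomial time and memory of sufficiently high degree, the constant in front of $d^{k/2}$ can be made arbitrarily small [KX, Li].

The best lower bound I know for memory-bounded algorithms is due to Dudeja and Hsu [DH]. For $\lambda\asymp1$, an algorithm with $p$ passes and $s$ bits needs $Nps\ge d^{\lceil(k+1)/2\rceil-o(1)}$. For one pass and near-linear memory this gives $N\ge d^{\lfloor k/2\rfloor-o(1)}$. That leaves open the exponent for odd $k$, and the logarithms and constants for every $k$.

### 1.2 The algorithm

For $Z\sim N(0,1)$ and noise level $\sigma$, define
$$\phi(x)=k\,\mathbb E(x+Z)^{k-1},\qquad \tau_*=\int_{d^{-1/2}}^\infty\frac{dx}{\phi(x)},\qquad N_*=\tau_*\frac{\sigma^2d^{k/2}}{\lambda^2},\qquad \kappa=\sup_{x>0}\frac{x}{\phi(x)}.$$

| order | $\tau_*$ (one pass), up to a factor $1+o(1)$ | $\kappa$ (many passes) |
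|---|---|---|
| $k=3$ | $\pi/6$ | $1/6$ |
| odd $k$ | $\int_0^\infty dx/\phi(x)$ | $\max_{x>0} x/\phi(x)$ |
| even $k$ | $\log d\,/\,(2k\,(k-1)!!)$ | $1/(k\,(k-1)!!)$ |

Let $f_T(w)=\mathbb E_z\langle T,(w+z)^{\otimes k}\rangle$, where $z\sim N(0,I_d)$. This is an explicit polynomial in $w$. Put $\ell=\log d$ and $N_0=\lceil N_*\ell^{-1/4}\rceil$. Given $\theta\in(0,1)$, put $\theta_n=\theta\ell^{-1/2}$ for $n<N_0$ and $\theta_n=\theta$ afterwards.

**Phase 1.** Draw $w_0$ uniformly from the sphere of radius $\ell$. Iterate
$$w_{n+1}=w_n+\theta_n\lambda\sigma^{-2}d^{-k/2}\,\nabla f_{T_{n+1}}(w_n)$$
until the first time $\nu$ with $|w_\nu|^2\ge\sqrt d\log\ell$.

**Phase 2.** Let $u=w_\nu/|w_\nu|$. Average the gradients $\nabla_u\langle T_n,u^{\otimes k}\rangle$ over the remaining samples, and normalize to obtain $\hat v$.

Our noise assumption is that, for a fixed $K_4$ and every unit-norm tensor $U$,
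$$\mathbb E\langle E_n,U\rangle=0,\qquad \mathbb E\langle E_n,U\rangle^2\le\sigma^2,\qquad \mathbb E\langle E_n,U\rangle^4\le K_4\sigma^4.\tag{N}$$

**Theorem 1 (upper bound).** Assume (N) and $\lambda^2/\sigma^2\le d^{k/2}/\log^2d$. Fix $\varepsilon\in(0,1)$ and take $\theta=1/(1+\varepsilon^2/4)$. If $N\ge(1+\varepsilon)N_*$, there is an event $\mathcal G$ of probability $1-o(1)$ such that
$$\mathbb E[\mathcal L\,1_{\mathcal G}]\le(1+\varepsilon)\frac{\sigma^2d}{k\lambda^2(N-N_*)}.$$
The $o(1)$ is uniform in $v,\lambda,\sigma,N$ and the noise law. If the noise entries are i.i.d. $N(0,\sigma^2)$, then $\mathcal L$ itself obeys this bound w.h.p.

**Corollary.** Assume only (N), and let $d$ be large and $0<\delta<1/2$. If $N\ge C(N_*+\log^3d)\log(1/\delta)$, one pass achieves
$$\mathcal L\le \frac{C\sigma^2d\log(1/\delta)}{\lambda^2N}$$
with probability $1-\delta$.

At constant noise level, the corollary has weaker hypotheses and a stronger conclusion than the main theorem of [DGLF].

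### 1.3 Optimality

Following [DH], a *$(p,s)$-algorithm* reads $T_1,\dots,T_N$ in order $p$ times and keeps $s$ bits between samples. Its update rules are arbitrary, and may be randomized and time-dependent. For fixed $\lambda$ and $\sigma$, our algorithm has $p=1$ and $s=O(d\log(dN))$.

In Theorems 2 and 3, $\lambda>0$ is fixed, the noise entries are i.i.d. $N(0,1)$, and $v$ is uniform on the sphere.

**Theorem 2 (one pass).** Fix $a\in[0,1/2)$ and $\varepsilon\in(0,1)$. Let $N_*^{(a)}=N_*$ for odd $k$, and $N_*^{(a)}=(1-2a)N_*$ for even $k$. Every $(1,s)$-algorithm with $s\le d^{1+a+o(1)}$ satisfies the following w.h.p.

- (a) If $N\le(1-\varepsilon)N_*^{(a)}$, then $\langle\hat v,v\rangle^2\le Cd^{-1/2}$.
- (b) If $N\ge(1+\varepsilon)N_*^{(a)}$, then $\displaystyle\mathcal L\ge(1-\varepsilon)\frac{d}{k\lambda^2(N-N_*^{(a)})}$.

At $a=0$, both the threshold and the error match Theorem 1.

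**Theorem 3 (many passes).** Fix $\varepsilon\in(0,1)$ and $\gamma\in(0,1/4)$.

- (a) Suppose $N\lambda^2\le(1-\varepsilon)\kappa d^{k/2}$. If $ps\le d^{k/2-\gamma}$ and $Nps\le d^{(k+3)/2-\gamma}$, then every $(p,s)$-algorithm has $\langle\hat v,v\rangle^2\le Cd^{-1/2}$ w.h.p. Both conditions hold when $ps\le d^{3/2-2\gamma}$.
- (b) If $N\lambda^2\ge(1+\varepsilon)\kappa d^{k/2}$, an algorithm with $p=O(\log d)$ and $s=O(d\log d)$ achieves $\mathcal L=o(1)$ w.h.p.

**Consequences.**

*The odd-order gap in [DH] closes.* Constant overlap requires $N\gtrsim d$ [MR]. It also requires $s\gtrsim d$, because there are only $2^s$ outputs and each cap has measure $e^{-\Omega(d)}$. Theorem 3(a) therefore gives $Nps\ge d^{k/2+1-o(1)}$ for every $k$. Theorem 1 attains this.

*The value of overparameterization depends on the parity of $k$.* For odd $k$, memory up to $d^{3/2-\gamma}$ does not even improve the one-pass constant. For even $k$, the factor $\log d$ is unavoidable in that range. It disappears if one stores a $d\times d$ matrix (Section 5).

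I do not determine the one-pass threshold for memory above $d^{3/2}$, nor its exact constant for even $k$ and $a>0$.

**Sources of ideas.** Smoothing comes from [ADGM, BCR, DNGL], and the drift-and-martingale view of SGD from [BGJ]. Expanding transcript likelihoods in Hermite polynomials follows [DH]. Truncating a likelihood ratio along a trajectory is in the spirit of [Raz, SER]. The main new ingredient is Proposition 5, an isoperimetric bound that produces the same function $\phi$ that drives gradient ascent.

## 2. Gaussian moment tensors

On $[0,\infty)$, $\phi$ is increasing, and $\phi(x)\ge\max(x,x^2)$. Its coefficients are nonnegative, so $\phi(tx)\le t^{k-1}\phi(x)$ for $t\ge1$.

Let $M_n(w)=\mathbb E(w+z)^{\otimes n}$ and $D(w,a)=k\operatorname{Sym}(a\otimes M_{k-1}(w))$. Then $\langle\nabla f_T(w),a\rangle=\langle T,D(w,a)\rangle$. We write $M[a]$ for the contraction of a symmetric tensor $M$ with $a$.

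**Lemma 4.** We have $\|M_n(w)\|^2=\rho_n(|w|^2)$ for a polynomial $\rho_n$ with nonnegative coefficients. Moreover:

1. For fixed $n$, uniformly in $y\ge0$, $\ \rho_n(y\sqrt d)=(1+O(d^{-1/2}))\,d^{n/2}\,\mathbb E(y+Z)^n$.
2. For all $n$ and $d\ge4$, $\ \rho_n(q)\le e^3n!\,(q+\sqrt d)^n$.
3. $\|D(w,a)\|^2\le k^2|a|^2\rho_{k-1}(|w|^2)$, and $\sum_i\|D(w,e_i)\|^2=k(d+k-1)\rho_{k-1}(|w|^2)$.
4. If $a\perp w$, then $\|D(w,a)\|^2\le|a|^2\big(k\rho_{k-1}(|w|^2)+k^4\rho_{k-3}(|w|^2)\big)$.

*Proof.* For an independent copy $z'$ of $z$, we have $\|M_n(w)\|^2=\mathbb E\langle w+z,w+z'\rangle^n$. A Gaussian integral gives
$$\sum_n\rho_n(q)\frac{t^n}{n!}=(1-t^2)^{-d/2}\exp\frac{qt}{1-t}.$$
All coefficients are nonnegative. Taking $t=1/(q+\sqrt d)$ proves 2.

The coefficient of $q^j$ in $\rho_n$ is $\frac{n!}{j!}[t^{n-j}](1-t^2)^{-d/2}(1-t)^{-j}$. For even $n-j$, it equals $(1+O(1/d))\binom nj d^{(n-j)/2}\,\mathbb EZ^{n-j}$. For odd $n-j$, it is $O(d^{(n-j-1)/2})$, and it vanishes if $j=0$. The inequality $y^j\le y^{j-1}+y^{j+1}$ absorbs the odd terms and proves 1.

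Write $D$ as a sum over the $k$ positions of $a$. This gives
$$\|D(w,a)\|^2=k|a|^2\|M_{k-1}(w)\|^2+k(k-1)\|M_{k-1}(w)[a]\|^2,$$
which proves 3. If $a\perp w$, Gaussian integration by parts gives $M_{k-1}(w)[a]=(k-2)\operatorname{Sym}(a\otimes M_{k-3}(w))$. This proves 4. ∎

## 3. Proof of Theorem 1

Rescale so that $\sigma=1$, and for the analysis extend the stream indefinitely. Put
$$b=d^{-1/2},\quad \Delta_n=\theta_n\lambda^2d^{-k/2}\le\ell^{-2},\quad s_n=\sum_{i<n}\Delta_i,\quad x_n=\langle w_n,v\rangle,\quad u_n=w_n-x_nv.$$
In this section, "time" is measured by $s_n$. Note that $1/C\le\tau_*\le C\ell$. The update is
$$w_{n+1}=w_n+\Delta_n\phi(x_n)v+\zeta_n,$$
where $\zeta_n$ is centered given the past. Write $\mathbb E_n$ for that conditional expectation. Whenever $|w_n|^2\le Y\sqrt d$, Lemma 4 and (N) give
$$\begin{aligned}
\mathbb E_n|\zeta_n|^2&\le(1+O(b))\,\theta_n\Delta_n\phi(Y)/b,\\
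\mathbb E_n\langle\zeta_n,a\rangle^2&\le C\theta_n\Delta_nb\,\phi(Y)|a|^2,\\
\mathbb E_n|\zeta_n|^4&\le C(\Delta_n\phi(Y)/b)^2.
\end{aligned}\tag{1}$$
The last line uses Minkowski's inequality over the coordinates.

Let $n_1$ be the first $n$ with $|x_n|\ge\ell$ or $s_n\ge\tau_*/\sqrt\theta$. Let $H(y)=\int_b^y dx/\phi(x)$. On $(0,\infty)$, $H$ is concave and increasing, with $H(\infty)=\tau_*$. For even $k$, put $c=\phi'(0)>0$.

**Step 1: the orthogonal part stays small.** Let $Y_n=b(|u_n|^2+\ell^2)$. For $n<n_1$, (1) applies with $Y=Y_n$. By concavity,
$$H(Y_{n+1})-H(Y_n)\le I_n:=\frac{b\,(2\langle u_n,\zeta_n\rangle+|\zeta_n|^2)}{\phi(Y_n)}.$$
By (1),
$$\mathbb E_nI_n\le(1+O(b))\theta\Delta_n,\qquad \mathbb E_nI_n^2\le C\Big(\frac{b^2\Delta_nY_n}{\phi(Y_n)}+\Delta_n^2\Big)\le C\Delta_n\ell^{-2}.$$
The variances sum to $O(1/\ell)$. By Doob's inequality, w.h.p.
$$H(Y_n)\le H(Y_0)+\theta s_n+o(1)\quad\text{for all }n\le n_1.\tag{2}$$

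Since $b\ell^2\le Y_0\le2b\ell^2$, we have $H(Y_0)=o(\tau_*)$. Hence $H(Y_n)\le(\sqrt\theta+o(1))\tau_*$, which forces $Y_n\le C$. For even $k$, $H(y)=c^{-1}\log(y/b)+O(1)$ on $(0,C]$. So w.h.p., for all $n\le n_1$,
$$Y_n\le C,\qquad\text{and for even }k\text{ also}\qquad \phi(Y_n)\le Cb\ell^2e^{cs_n}.\tag{3}$$
In particular, $\nu\ge n_1$.

**Step 2: the noise along $v$ is negligible.** Let $\xi_n=\sum_{i<n}\langle\zeta_i,v\rangle$, stopped at $n_1$ or when (3) first fails. We construct $a_n\ge0$ such that, w.h.p. and uniformly up to $n_1$,
$$x_n=(1+o(1))a_n+o(1),\qquad a_{n+1}\ge a_n+(1-o(1))\Delta_n\phi(a_n),\qquad H(a_0)\ge-o(1).\tag{4}$$

*Odd $k$.* Take $a_n=\sum_{i<n}\Delta_i\phi(x_i)$. By (1) and (3), $\mathbb E\max_n\xi_n^2=O(b)$. Thus $x_n-a_n=x_0+\xi_n=o(1)$ w.h.p. Since $\phi>0$ and $\phi'/\phi$ is bounded on $\mathbb R$, (4) follows.

*Even $k$.* Replacing $v$ by $-v$ if necessary, assume $x_0>0$. The ratio $x_0/(b\ell)$ converges in law to $|Z|$, so $x_0\ge b$ w.h.p. The Hájek–Rényi–Chow maximal inequality gives
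$$\mathbb P\Big(\max_ne^{-3cs_n/4}|\xi_n|>t\,b\ell\Big)\le\frac{C}{t^2}\sum_i\theta_i\Delta_ie^{-cs_i/2}\le\frac C{t^2}\big(\ell^{-1/2}+e^{-cs_{N_0}/2}\big).$$
We have $s_{N_0}\asymp\ell^{1/4}\to\infty$. Hence w.h.p. $|\xi_n|\le o(1)\,x_0e^{3cs_n/4}$ for all $n$.

Take $a_n=x_0+\sum_{i<n}\Delta_i\phi(x_i)$. Suppose $a_n\ge x_0e^{3cs_n/4}$. Then $x_n=(1+o(1))a_n$, so
$$\phi(x_n)\ge(1-o(1))\phi(a_n)\ge(1-o(1))ca_n.$$
This gives $a_{n+1}\ge a_ne^{3c\Delta_n/4}$. Induction proves (4).

**Step 3: the overlap escapes.** Fix $A\ge1$. For $a\le A$,
$$\phi(a+\Delta_n\phi(a))\le(1+C_A\ell^{-2})\phi(a).$$
So while $a_n\le A$, (4) gives $H(a_{n+1})\ge H(a_n)+(1-o(1))\Delta_n$. This stage lasts time at most $(1+o(1))\tau_*$.

Since $\phi(a)\ge a^2$, doubling from a level $a\ge A$ takes time at most $2/a+\ell^{-2}$. Reaching $4\ell$ therefore takes further time at most $4/A+o(1)$. As $A$ is arbitrary, w.h.p.
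$$s_{n_1}\le(1+o(1))\tau_*,\qquad x_{n_1}\ge\ell,\qquad |u_{n_1}|^2\le C\sqrt d.$$

**Step 4: Phase 1 ends near $v$.** For $n_1\le n<\nu$, (1) applies with $Y=\log\ell$. Consider the time interval of length $C_1/\ell$ after $n_1$, stopped at $\nu$. By Doob's inequality, w.h.p. the accumulated noise throughout this interval has squared norm $o(\sqrt d)$, and its component along $v$ is at most $1$ in absolute value.

On that event, $a'_n=x_{n_1}+\sum_{n_1\le i<n}\Delta_i\phi(x_i)$ satisfies $x_n\ge a_n'/2$. So it doubles from level $a$ in time at most $4/a+\ell^{-2}$. After $O(\ell)$ doublings the stopping rule must fire. These doublings take total time $O(1/\ell)$, which fits in the interval when $C_1$ is large. Hence w.h.p.
$$\nu\le(\theta^{-1}+o(1))N_*,\qquad \langle u,v\rangle^2\ge1-C/\log\ell.$$
Call this event $\mathcal G$. On it, $N-\nu\ge(1-\varepsilon/3)(N-N_*)$.

**Step 5: Phase 2.** Given Phase 1, the averaged gradient is $\alpha v+\zeta$, where $\alpha=k\lambda\langle u,v\rangle^{k-1}$. The computation in Lemma 4(3), with $u^{\otimes(k-1)}$ in place of $M_{k-1}$, gives
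$$\mathbb E|\zeta|^2\le\frac{k(d+k-1)}{N-\nu}.$$
Since $\mathcal L\le|\zeta|^2/\alpha^2$, the expectation bound follows. For Gaussian noise, $\zeta$ is Gaussian with covariance $(kI+k(k-1)uu^\top)/(N-\nu)$, so $|\zeta|^2$ concentrates. ∎

**Precision.** For fixed $\lambda$ and $\sigma$, round each stored coordinate randomly and without bias to a grid of mesh $d^{-10k}$. We used (1) only with $Y\ge b$, so (1) and Step 5 absorb these errors. Thus $O(d\log(dN))$ bits suffice w.h.p.

**Proof of the corollary.** If $\lambda^2/\sigma^2>d^{k/2}/\ell^2$, increase $\sigma$ in Phase 1 until equality holds. Phase 1 then uses $O(\ell^3)$ samples, and Step 5 still holds with the true $\sigma$.

Split the stream into $\Theta(\log(1/\delta))$ equal parts and run the algorithm on each. By Markov's inequality, each run meets the claimed bound with probability at least $0.9$. Return the output with the smallest median distance to the others, in the metric $(1-\langle\cdot,\cdot\rangle^2)^{1/2}$ on lines. Chernoff's bound and the triangle inequality finish the proof. ∎

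## 4. Lower bounds

Let $\mu$ be the uniform measure on the sphere. We use two standard facts.

- **Lévy's inequality** [MS]. If $\mu(G)\ge1/2$, the points at angle more than $\vartheta$ from $G$ have measure at most $e^{-(d-2)\vartheta^2/2}$.
- **Hermite tensors.** For a standard Gaussian vector $g$, the tensors $He_j(g)$ of different degrees are orthogonal, and $\|\langle He_j(g),U\rangle\|_{L^2}\le\sqrt{j!}\,\|U\|$. By hypercontractivity, the $L^n$ norm is at most $n^{j/2}$ times the $L^2$ norm for $n\ge2$.

### 4.1 Transcripts

By averaging over the random seed, assume the algorithm is deterministic. In Sections 4.1–4.3, assume
$$\max(ps,d)\le m\le d^{k/2-\gamma},\qquad N\le d^k,$$
for a fixed $\gamma>0$.

Let $\Pi_t$ list the first $t$ memory states, for $0\le t\le pN$. The inputs producing a given transcript form a product set $\prod_iA_i$. Hence the samples are independent given $v$ and $\Pi_t$.

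Let $\mathbb P$ be the true joint law. Under $\mathbb P_0$, let $v\sim\mu$ and let the samples be pure noise, independent of $v$. Define
$$L_v(T)=e^{\lambda\langle T,v^{\otimes k}\rangle-\lambda^2/2},\qquad L_{i,t}=\mathbb E_0[L_v(T_i)\mid v,\Pi_t],\qquad \mathcal R_t=\prod_iL_{i,t}.$$
Then $\mathcal R_t$ is the likelihood ratio of $(v,\Pi_t)$. For any event $\mathcal E$ determined by $(v,\Pi_t)$,
$$\mathbb P(\mathcal E,\ \log\mathcal R_t\le y)\le e^y\,\mathbb P_0(\mathcal E).\tag{5}$$

Truncate the Hermite expansion of $L_v-1$ at degree $J=\lceil\log d\rceil$:
$$P_v(T)=\sum_{j=1}^J\frac{\lambda^j}{j!}\langle He_j(T),v^{\otimes jk}\rangle,\qquad \Lambda_{i,t}=\mathbb E_0[P_v(T_i)\mid v,\Pi_t].$$
Let $r=2\lceil d\log^3d\rceil$. For $B\subseteq[N]$, put
$$\beta_B=\lambda^2|B|d^{-k/2},\qquad \mathrm{err}_B=d^{-k/2}\big(|B|\,m\,d^{-3/2}+\sqrt{r|B|}+r\big).$$

### 4.2 The isoperimetric bound

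**Proposition 5.** Fix $\varepsilon,C_0>0$. For every $t,i,B$ and $x\in(0,C_0]$, each of the following inequalities fails with $\mathbb P_0$-probability at most $2e^{-x\sqrt d/2}$:
$$|\Lambda_{i,t}|\le d^{-\gamma/3},\qquad\qquad \sum_{i\in B}\Lambda_{i,t}^2\le\sqrt d\,\big[(1+\varepsilon)\beta_B\phi(x)+C\,\mathrm{err}_B\big].$$

The proof writes $v$ as a typical Gaussian direction $g$ plus a small shift $h$. The part of $\Lambda_{i,t}$ of Hermite degree at most one in $g$ gives $\phi$. The memory bound controls the rest.

*Proof.* It suffices to obtain the factor $1+O(\varepsilon)$. We drop the index $t$. We repeatedly use that, for $0<y\le d^{-\Omega(1)}$ and $j_0\in\{1,2\}$,
$$\sum_{j=j_0}^J(Cj^ky)^{j/2}=O(y^{j_0/2}).\tag{6}$$

**Step 1: the coefficients are small.** Fix all samples except $T_i$. The transcript is then determined by the at most $m$ bits written while reading $T_i$. So the possible sets $A_i$ partition the sample space into at most $2^m$ cells. Outside probability $Ne^{-m}$, every $A_i$ therefore has Gaussian measure at least $e^{-2m}$.

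Write $\Lambda_i=\sum_j\langle\Theta_{ij},v^{\otimes jk}\rangle$, where $\Theta_{ij}$ is the full symmetrization of $\frac{\lambda^j}{j!}\mathbb E_0[He_j(T_i)\mid\Pi]$. On the event above, Hölder's inequality with exponent $2m$ and hypercontractivity give
$$\|\Theta_{ij}\|\le e\,(2\lambda^2m)^{j/2}.\tag{7}$$

**Step 2: the decomposition.** Put $q=(1+\varepsilon)x\sqrt d$ and
$$\mathcal K=\big\{(g,h):\ \big||g|^2-d\big|\le4\sqrt d,\ \ h\perp g,\ \ |h|^2\le q\big\}.$$
On $\mathcal K$, the number $\alpha=1/|g+h|$ satisfies $\alpha^K\le(1+o(1))d^{-K/2}$ for all $K\le Jk$.

Compare terms of degree $K$ in $a$ in the identity $e^{\langle a,g+h\rangle}=e^{\langle a,g\rangle-|a|^2/2}e^{\langle a,h\rangle+|a|^2/2}$. This gives
$$(g+h)^{\otimes K}=\sum_{l=0}^K\binom Kl\operatorname{Sym}\big(He_l(g)\otimes M_{K-l}(h)\big).\tag{8}$$
Let $W_K(g,h)$ be the sum of the terms $l=0,1$. Define
$$\psi_{g,h}(T)=\sum_{j=1}^J\frac{\lambda^j}{j!}\alpha^{jk}\langle He_j(T),W_{jk}(g,h)\rangle,\qquad F_i(g,h)=\mathbb E_0[\psi_{g,h}(T_i)\mid\Pi],$$
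$$S_i^{(l_0)}(g)=\sum_{j=1}^J\sum_{l=l_0}^{jk}2d^{-jk/2}\binom{jk}l\big\|\Theta_{ij}[He_l(g)]\big\|\,\rho_{jk-l}(q)^{1/2}.$$
If $v=\alpha(g+h)$ with $(g,h)\in\mathcal K$, then (8) and Cauchy–Schwarz give
$$|\Lambda_i|\le S_i^{(0)}(g),\qquad |\Lambda_i-F_i(g,h)|\le S_i^{(2)}(g).\tag{9}$$

For standard Gaussian $g$, we have $\mathbb E\|\Theta[He_l(g)]\|^2\le l!\,\|\Theta\|^2$. By Lemma 4(2), (7) and (6), for $l_0\in\{0,2\}$,
$$\|S_i^{(l_0)}\|_{L^2(g)}\le d^{-l_0/4}\sum_j(Cj^kmd^{-k/2})^{j/2}\le C\sqrt m\,d^{-(k+l_0)/4}.\tag{10}$$

**Step 3: a bound on $\sum_iF_i^2$, uniform over $\mathcal K$.** First fix $(g,h)\in\mathcal K$. Lemma 4(2) gives $\alpha^K\|W_K\|\le(CK)^{K/2}d^{(1-K)/4}$. Since $rd^{-k/2}\le d^{-1/3}$, hypercontractivity and (6) show that
$$\|\psi_{g,h}\|_{L^n}\le d^{1/4}\sum_j(Cj^knd^{-k/2})^{j/2}\le C\sqrt n\,d^{-(k-1)/4}\qquad(2\le n\le2r).\tag{11}$$

We need the variance more precisely. The degrees $j\ge2$ contribute $O(d^{1/2-k})$. For $j=1$, we have $W_k=M_k(h)+D(h,g)$, and $\|M_k(h)\|^2\le Cd^{k/2}$. Because $h\perp g$, parts 1 and 4 of Lemma 4 give
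$$\|D(h,g)\|^2\le(1+O(\varepsilon))\,d^{(k+1)/2}\phi(x)+Cd^{(k-1)/2}.$$
Consequently,
$$\mathbb E_0\psi_{g,h}^2\le\lambda^2d^{-(k-1)/2}\big[(1+O(\varepsilon))\phi(x)+Cd^{-1/2}\big].\tag{12}$$

The variables $X_i=\psi_{g,h}(T_i)^2-\mathbb E_0\psi_{g,h}^2$ are independent and centered. By (11), $\|X_i\|_{L^n}\le Cn\,d^{-(k-1)/2}$ for $n\le r$. Therefore
$$\Big\|\sum_{i\in B}X_i\Big\|_{L^r}\le Cd^{-(k-1)/2}\big(\sqrt{r|B|}+r\big).$$
This is Bernstein's moment bound. It uses only moments up to order $r$: symmetrize, expand the $r$-th power, and compare term by term with scaled Laplace variables.

By Jensen's inequality,
$$\sum_{i\in B}F_i^2\le|B|\,\mathbb E_0\psi_{g,h}^2+\mathbb E_0\Big[\sum_{i\in B}X_i\,\Big|\,\Pi\Big].$$
Conditional expectation contracts $L^r$. So Markov's inequality, (12) and $m\ge d$ show that, outside probability $e^{-r}$,
$$\sum_{i\in B}F_i(g,h)^2\le\sqrt d\,\big[(1+O(\varepsilon))\beta_B\phi(x)+C\,\mathrm{err}_B\big].\tag{13}$$

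Under (7), the function $F_i=\sum_j\alpha^{jk}\langle\Theta_{ij},W_{jk}\rangle$ has supremum and Lipschitz constant at most $e^{O(\log^2d)}$ on $\mathcal K$. A net of mesh $e^{-C\log^2d}$ has $e^{O(d\log^2d)}$ points. By a union bound, (7) holds and (13) holds on all of $\mathcal K$, outside probability
$$Ne^{-m}+e^{-r/2}\le e^{-x\sqrt d/2}.$$

**Step 4: isoperimetry.** Fix such a transcript. Under $\mathbb P_0$, $v$ is still uniform. Consider the compact set of $g$ satisfying
$$\big||g|^2-d\big|\le4\sqrt d,\qquad \sum_{i\in B}S_i^{(2)}(g)^2\le4\sum_{i\in B}\|S_i^{(2)}\|_{L^2}^2.$$
Its Gaussian measure is at least $1-\frac18-\frac14$. So its set of directions has $\mu$-measure at least $1/2$.

Take $\vartheta^2=x\sqrt d/(d-2)$. By Lévy's inequality, outside probability $e^{-x\sqrt d/2}$, $v$ lies within angle $\vartheta$ of one of these $g$. Then $v=(g+h)/|g+h|$, with $h\perp g$ and $|h|^2\le|g|^2\tan^2\vartheta\le q$. By (10),
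$$\sum_{i\in B}S_i^{(2)}(g)^2\le C|B|\,m\,d^{-k/2-1}\le C\sqrt d\,\mathrm{err}_B.$$
Combining this with (9) and (13) proves the second inequality.

For the first, repeat this step with $S_i^{(0)}$. It gives $|\Lambda_i|\le C\sqrt m\,d^{-k/4}\le d^{-\gamma/3}$. ∎

### 4.3 Following the likelihood ratio

Put
$$u_{i,t}=1-1/L_{i,t},\qquad V_t(B)=\sum_{i\in B}u_{i,t}^2,\qquad V_t=V_t([N]).$$

**Lemma 6.** Fix $\varepsilon,\eta,C_0>0$. Let $\mathcal X\subset[d^{\eta-1/2},C_0]$ be a deterministic set of size $d^{o(1)}$, and fix a partition of $[N]$ into blocks. With $\mathbb P$-probability $1-o(1)$, the following holds for all $t$ and all $x\in\mathcal X$. If $V_{t'}\le x\sqrt d$ for every $t'<t$, then $\log\mathcal R_t\le x\sqrt d$, and every block $B$ satisfies
$$V_t(B)\le\sqrt d\,\big[(1+\varepsilon)\beta_B\phi(x)+C\,\mathrm{err}_B\big].$$

*Proof.* Again a factor $1+O(\varepsilon)$ suffices. Expectations without a subscript are under $\mathbb P$, and martingales refer to the filtration generated by $(v,\Pi_t)$. We show that four events hold w.h.p.

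(i) *The quantity $U=\max_{i,t}\max(L_{i,t},1/L_{i,t})$ is at most $d$.*

We have $1/L_{i,t}=\mathbb E[1/L_v(T_i)\mid v,\Pi_t]$. By Jensen's inequality, $L_{i,t}\le\mathbb E[L_v(T_i)\mid v,\Pi_t]$. The variable $L_v(T_i)$ is lognormal with fixed parameters. Doob's inequality gives $\mathbb EU^n\le C_nN$ for every fixed $n$. Thus $\mathbb EU^2\le d^{o(1)}$.

(ii) *For all $i$ and $t$, $|L_{i,t}-1-\Lambda_{i,t}|\le d^{-k}$.*

Let $R=|L_v-1-P_v|$. Then $\mathbb E_0R^2=\sum_{j>J}\lambda^{2j}/j!=d^{-\omega(1)}$. Also,
$$|L_{i,t}-1-\Lambda_{i,t}|\le L_{i,t}\,\mathbb E[(R/L_v)(T_i)\mid v,\Pi_t].$$
The last factor is a nonnegative martingale with mean $\mathbb E_0R$. Apply Doob's inequality, a union bound over $i$, and (i).

(iii) *For each $x\in\mathcal X$, the sum $\Sigma_t=\sum_iu_{i,t}$ satisfies $|\Sigma_t|\le(x\sqrt d)^{2/3}$ until $V_t$ first exceeds $x\sqrt d$.*

Each $u_{i,t}$ is a martingale starting at zero, and at most one of them changes at each step. Hence $\Sigma_t^2-V_t$ is a martingale. At the stopping time, $V_t\le x\sqrt d+U^2$. Doob's inequality bounds the failure probability by $2(x\sqrt d)^{-1/3}\le2d^{-\eta/3}$. Now take a union bound over $\mathcal X$.

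(iv) *For all $t$ and $x\in\mathcal X$ with $\log\mathcal R_t\le(1+\varepsilon/2)x\sqrt d/2$, the conclusions of Proposition 5 hold at level $(1+\varepsilon)x$, for every $i$ and every block.*

By (5), each individual failure has probability at most $2e^{-\varepsilon d^\eta/4}$. There are only polynomially many.

Now assume (i)–(iv) and fix $x$. We argue by induction on $t$, also maintaining $\max_i|u_{i,t}|\le2d^{-\gamma/3}$. At $t=0$, every $u_{i,0}$ is zero. Taylor expansion and (iii) give
$$\log\mathcal R_{t-1}=-\sum_i\log(1-u_{i,t-1})=\Sigma_{t-1}+\big(\tfrac12+o(1)\big)V_{t-1}\le\big(\tfrac12+o(1)\big)x\sqrt d.$$
By (i), one more step adds at most $2\log d=o(x\sqrt d)$. So (iv) applies at time $t$. Together with (ii), it gives $|u_{i,t}|\le(1+o(1))(|\Lambda_{i,t}|+d^{-k})$. This yields the bounds on both $\max_i|u_{i,t}|$ and $V_t(B)$. ∎

### 4.4 Proofs of Theorems 3(a) and 2(a)

It suffices to show that the final likelihood ratio satisfies
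$$\log\mathcal R\le C_0\sqrt d\quad\text{w.h.p.}\tag{14}$$
Indeed, $\hat v$ is independent of $v$ under $\mathbb P_0$. So $\mathbb P_0(\langle\hat v,v\rangle^2>Cd^{-1/2})\le2e^{-C\sqrt d/3}$. Now apply (5) with $C>3C_0$.

**Many passes.** Take $m=\max(ps,d)$ and the single block $B=[N]$. The hypotheses give $\mathrm{err}_B=o(1)$. By the definition of $\kappa$, there are fixed $x,\varepsilon'>0$ with $(1+2\varepsilon')\beta_B\phi(x)\le x$. Apply Lemma 6 with $\varepsilon'$. By induction, $V_t\le x\sqrt d$ for all $t$, and (14) follows. This proves Theorem 3(a).

**One pass.** Choose small fixed $\eta,\varepsilon'>0$ with $a+2\eta<1/2$. Put $m=d^{1+a+\eta}$ and $x_0=d^{a+2\eta-1/2}$. Cut the stream into consecutive blocks of size $\lceil d^{k/2}/\log d\rceil$, padding the last with ignored samples. Let $\beta\asymp1/\log d$ be their common value of $\beta_B$.

Solve $X'=\phi(X)$ with $X(0)=x_0$, and set $x_j=X((1+2\varepsilon')\beta j)$. The solution blows up at time
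$$\int_{x_0}^\infty\frac{dx}{\phi(x)}=\begin{cases}(1+o(1))\,\tau_*&k\text{ odd},\\(1-2a-4\eta+o(1))\,\tau_*&k\text{ even}.\end{cases}$$
Suppose $N\le(1-\varepsilon)N_*^{(a)}$. For small enough $\eta$ and $\varepsilon'$, we use at most a fraction $1-\varepsilon/2$ of this time. Hence all $O(\log^2d)$ levels $x_j$ are bounded by a constant $C_0$.

In this range, $(\log\phi(X))'=\phi'(X)$ is bounded. Therefore $x_j-x_{j-1}=(1+2\varepsilon'+o(1))\beta\phi(x_j)$. Also,
$$\mathrm{err}_B/\beta=O\big(d^{a+\eta-1/2}+d^{1/2-k/4}\log^2d\big)=o(\phi(x_0)).$$
Here we used $\phi(x_0)\ge1$ for odd $k$, and $\phi(x_0)\ge x_0$ for even $k\ge4$. It follows that
$$x_{j-1}+(1+\varepsilon')\beta\phi(x_j)+C\,\mathrm{err}_B\le x_j.$$

While block $j$ is being read, $u_{i,t}$ is frozen on earlier blocks and is zero on later ones. Lemma 6 and induction therefore give $V_t\le x_j\sqrt d$ throughout block $j$. This proves (14) and Theorem 2(a). ∎

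### 4.5 Proof of Theorem 2(b)

Fix a small $\varepsilon'>0$. Let $\Pi$ be the transcript of the first $N_1=\lfloor(1-\varepsilon')N_*^{(a)}\rfloor$ samples. It satisfies (14).

Give the estimator $\Pi$ and all later samples. The later samples have the sufficient statistic
$$Y=\sqrt t\,v^{\otimes k}+E,\qquad t=\lambda^2(N-N_1)\gg d,$$
where $E$ is standard Gaussian. Let $Q_v$ be the law of $Y$, and let $Q=\int Q_u\,\mu(du)$. Put $\varrho^2=d/(kt)$. Let $\omega$ be the volume of a $(d-1)$-dimensional ball of radius $\varrho$, divided by the area of the unit sphere.

For $h\perp v$ with $|h|\le3\varrho$, put $u=\sqrt{1-|h|^2}\,v+h$. By the standard net argument, the injective norm of $E$ is $O(\sqrt d)$ w.h.p. Thus, uniformly in $h$,
$$\langle E,u^{\otimes k}-v^{\otimes k}\rangle=\sqrt k\,\langle\xi,h\rangle+O(\sqrt d\,\varrho^2),$$
where $\xi$ is standard Gaussian on $v^\perp$. We also have $\|u^{\otimes k}-v^{\otimes k}\|^2\le k|h|^2$ and $\sqrt{td}\,\varrho^2=o(d)$. Hence
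$$\log\frac{dQ_u}{dQ_v}(Y)\ge\tfrac12|\xi|^2-\tfrac12\big|\sqrt{kt}\,h-\xi\big|^2-o(d).$$
W.h.p. $|\xi|^2=d+o(d)$. Integrating over the ball $|h-\xi/\sqrt{kt}|\le\varrho$ then gives $dQ/dQ_v\ge\omega e^{-o(d)}$.

Consider the reference law under which $v$, the null transcript and $Y\sim Q$ are independent. By the last bound and (14), the true density with respect to this law is w.h.p. at most $e^{o(d)}/\omega$.

Under the reference law, the event $\mathcal L\le(1-\varepsilon')\varrho^2$ places $v$ in one of two caps. Its probability is at most $4\omega(1-\varepsilon')^{(d-1)/2}$. So its true probability is $o(1)$. Taking $\varepsilon'$ small in terms of $\varepsilon$ completes the proof. ∎

## 5. Proof of Theorem 3(b)

Put $\tau=(1+\varepsilon/2)\kappa$. Let $\bar T$ be the average of the first $n=\lceil\tau d^{k/2}/\lambda^2\rceil$ samples. Hold out another $\lfloor\varepsilon\kappa d^{k/2}/(3\lambda^2)\rfloor$ samples. One pass can compute any $O(d)$ linear functionals of $\bar T$.

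The procedures below apply to $\bar T$ either a bounded number of polynomial steps or $O(\log d)$ steps of the power method. So $O(\log d)$ bits per coordinate suffice.

**Even $k$.** Here $\kappa=1/\phi'(0)$, and we use the symmetrized form of the partial-trace method of [HSSS]. The Hessian $\nabla^2f_{\bar T}(0)$ has mean $\lambda\phi'(0)vv^\top$. Its noise is a centered Gaussian symmetric matrix whose law is invariant under orthogonal conjugation. It is therefore a multiple of a GOE matrix plus a random multiple of the identity.

Letting $w\to0$ in Lemma 4 shows that each noise column has expected squared norm $(1+o(1))\phi'(0)d^{k/2}/n$. It also shows that each diagonal entry has variance $O(d^{k/2-1}/n)$. After rescaling, the Hessian is w.h.p. within $o(1)$ in operator norm of
$$\vartheta\,vv^\top+W,\qquad \vartheta=\sqrt{\tau/\kappa}>1,$$
where $W$ is GOE with limiting spectrum $[-2,2]$.

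By [BN], the top eigenvalue tends to $\vartheta+1/\vartheta$ and the others stay within $[-2-o(1),2+o(1)]$. The top eigenvector has squared overlap tending to $1-\vartheta^{-2}$. So $O(\log d)$ power iterations from a random start give constant overlap w.h.p. Phase 2 on the held-out samples then gives $\mathcal L=o(1)$.

If the Hessian is stored, using $d^2$ numbers, this procedure needs only one pass.

**Odd $k$.** We use a cavity recursion in which coordinate blocks are removed to make the independence exact. Define $\chi_0=0$ and $\chi_{t+1}=\tau\phi(\chi_t)$. Then $\chi_1>0$ and $\chi_{t+1}\ge(\tau/\kappa)\chi_t$. Fix $p$ so that $L=\chi_p$ is large.

Split the coordinates into $R$ nearly equal blocks, where $R$ is a constant that is large in terms of $p$. For each set $S$ of at most $p-t$ blocks, we define a vector $w^{t,S}$ supported outside $S$. Start with $w^{0,S}=0$. For a coordinate $i$ in a block $B\notin S$, put
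$$w^{t+1,S}_i=\frac\tau\lambda\Big\langle\bar T,\ k\operatorname{Sym}\big(e_i\otimes M'_{k-1}(w^{t,S\cup\{B\}})\big)\Big\rangle.$$
Here $M'$ is the moment tensor formed within the coordinates outside $S\cup\{B\}$. The recursion uses $p$ passes and $O(1)$ vectors.

By induction, $w^{t,S}$ depends only on entries of $\bar T$ with no index in $S$. Condition on $v$ and $w=w^{t,S\cup\{B\}}$. The coordinates $w_i^{t+1,S}$, for $i\in B$, are then independent Gaussians with
$$\text{mean }\ \tau k\,\mathbb E_Z(\langle w,v\rangle+\varsigma Z)^{k-1}v_i,\qquad\text{variance }\ (1+o(1))\,\tau d^{-k/2}k\|M'_{k-1}(w)\|^2.$$
Here $\varsigma^2$ is the squared norm of $v$ outside $S\cup\{B\}$.

W.h.p. each block carries $1/R+o(1)$ of $|v|^2$. Lemma 4(1), Gaussian concentration and induction on $t$ now give, w.h.p.,
$$\langle w^{t,S},v\rangle=\chi_t+O_p(1/R)+o(1),\qquad d^{-1/2}|w^{t,S}|^2=\chi_t+O_p(1/R)+o(1),$$
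where $O_p$ hides a constant depending on $p$ but not on $R$.

Run Phase 1 on the held-out samples, starting from $w_0=w^{p,\emptyset}$ and using $\theta_n\equiv\theta=4^{-k}$. In the notation of Section 3, $x_0\ge L/2$ and $Y_0\le2L$. Put $\tau'=\int_{L/2}^\infty dx/\phi(x)$, and use $2\tau'$ as the time limit in the definition of $n_1$.

Since $\phi(4x)\le4^{k-1}\phi(x)$,
$$\int_{2L}^\infty\frac{dx}{\phi(x)}\ge16\,\theta\tau'.$$
By (2), $H(Y_n)$ increases by at most $2\theta\tau'+o(1)$, so $Y_n$ stays bounded. Steps 2–4 of Section 3 now apply with $a_0=x_0$.

Phase 1 therefore ends after at most $(4^k\tau'+o(1))d^{k/2}/\lambda^2$ samples, with overlap $1-o(1)$. For large $L$, this is less than half of the held-out samples. Phase 2 on the rest gives $\mathcal L=o(1)$. ∎
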